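\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\tors}{\mathrm{tor}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{BigThm}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\numberwithin{equation}{section}

\begin{document}
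\title{Abelian points on genus one curves of $2$-power index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C/\Q$ be an everywhere locally soluble curve of genus one whose index
is a power of $2$. If the Jacobian of $C$ has root number $-1$ and its
$2$-division field has degree six, we show that $C$ has a point over a
compositum of real quadratic fields. When the analytic rank exceeds one, the
proof uses the recently announced $2$-converse theorem.
\end{abstract}

\maketitle


\section{Introduction}\label{S:intro}


A curve $C/\Q$ of genus one may have points over every completion of $\Q$
without having a rational point, and one would like to know how simple a
number field will supply a global point. \c{C}iperiani and Wiles \cite{CW}
proved that a solvable extension suffices if the Jacobian $E$ of $C$ is
semistable. They use Heegner points over ring class fields, and these fields
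are in general not abelian over $\Q$. Clark \cite{Cl} constructed curves of
genus one with no point over the maximal abelian extension
$\Q^{\mathrm{ab}}$, but the obstruction in his examples is local. There
remains the question of whether a locally soluble curve has an abelian point,
or equivalently whether the Tate--Shafarevich group $\Sha(E/\Q)$ capitulates
in $\Q^{\mathrm{ab}}$. A curve of index $2$ obviously has such a point. We know
of no general result for any larger index; already for index $4$, a hyperplane
section usually has Galois group $S_4$.

Here we treat curves whose index is an arbitrary power of $2$. The answer turns
out to be sensitive to the root number $w(E)$.

\begin{BigThm}\label{A}
Let $E/\Q$ be an elliptic curve with $\Gal(\Q(E[2])/\Q)\simeq S_3$ and
$w(E)=-1$. Then every curve representing an element of $\Sha(E/\Q)[2^\infty]$
has a point over a totally real field of the form
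$\Q(\sqrt{D_1},\dots,\sqrt{D_r})$. This field may be chosen so that any given
finite set of primes splits completely in it.
\end{BigThm}

We do not assume that $\Sha(E/\Q)$ is finite. If $L'(E,1)=0$, the last step of
the proof uses the rank one $2$-converse theorem of the recent preprint
\cite{OA}, which is stated as Theorem \ref{converse} below. If $L'(E,1)\ne0$,
we give an argument that is independent of \cite{OA}. Both cases rest on the
following statement about Selmer groups, which holds over any number field
and in any dimension.

\begin{BigThm}\label{B}
Let $K$ be a number field, let $f\in K[x]$ have odd degree $n\ge3$ and Galois
group $S_n$, and let $A$ be the Jacobian of $y^2=f(x)$. Suppose that
$\Sel_{2^\infty}(A/K)$ has odd corank, and let $c\in\Sel_{2^\infty}(A/K)$.
Then there are quadratic twists $A_1,\dots,A_r$ of $A$, each of
$2^\infty$-Selmer corank one, and divisible elements
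$c_i\in\Sel_{2^\infty}(A_i/K)$, such that
$$
c=c_1+\dots+c_r
$$
over the multiquadratic extension $F/K$ which trivialises these twists. One may
require any given finite set of places to split completely in $F$.
\end{BigThm}

The proof takes place over an infinite multiquadratic extension in which every
twist of $A$ has odd Selmer corank. The dual Selmer group is presented by a
square matrix $\Phi$, whose determinant is then forced to vanish. We interpolate
$\Phi$ $2$-adically, taking as variables the \emph{numbers} of auxiliary primes
of various types that divide the twisting parameter. The primes are chosen so
that the linear term of the resulting power series is a generic alternating
matrix. This implies that a certain cokernel is torsion-free, and Theorem
\ref{B} follows by duality.

Several ingredients have precedents. Presenting a Selmer group by a square
matrix whose derivatives are arithmetic pairings is an idea of Mazur and Rubin
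\cite{MR1}, and primes which leave the $2$-Selmer group unchanged are used in
\cite{MR2} and \cite{KL}. Measures on infinite products of finite cyclic groups
are the basis of the work of Kriz and Nordentoft \cite{KN}. The Chebotarev
argument of \S\ref{S:characters} is modelled on the description, by Smith
\cite{Sm1} and Morgan \cite{Mo}, of the variation of the Cassels--Tate pairing
under twisting. Relations among the $2^k$-Selmer groups of a cube of twists are
central to \cite{Sm2}.

Theorem \ref{A} does not settle the question of abelian points in general. It
says nothing about the odd part of $\Sha(E/\Q)$, or about curves with smaller
$2$-division field. When $w(E)=+1$ there is a real obstacle: we show in
Proposition \ref{even} that a class of order $2^m$ cannot capitulate in a
multiquadratic field unless that field accounts for at least $2^{m-O_E(1)}-1$
twists of even sign and positive rank.


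\section{Selmer groups}\label{S:selmer}


Let $K$ and $A$ be as in Theorem \ref{B}, and put
$$
T=T_2(A),\qquad V=A[2],\qquad W=A[2^\infty].
$$
The group $\Gal(K(V)/K)=S_n$ acts absolutely irreducibly on $V$, and the
permutation module $\F_2^n$ is $V\oplus\F_2$. It follows that an $n$-cycle fixes
no nonzero vector of $V$. Since $H^1(S_n,\F_2^n)=\Hom(S_{n-1},\F_2)$ and
$H^1(S_n,\F_2)$ both have order two, we also have
\begin{equation}\label{vanishing}
H^0(S_n,V)=H^1(S_n,V)=0.
\end{equation}

Let $\Sigma$ be any finite set of places of $K$ which contains the archimedean
places, the primes above $2$, the primes of bad reduction, and a set of
generators of the class group. Call a prime $v\notin\Sigma$ \emph{silent} if its
Frobenius in $S_n$ is an $n$-cycle. Let $\Xi$ be the group of continuous
homomorphisms $\chi:G_K\to\F_2$ which are trivial on the decomposition groups
$G_v$ for $v\in\Sigma$, and are ramified only at silent primes. We write $\Xi$
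additively. Let $F_\infty$ be the field cut out by $\Xi$. Every nonzero
$\chi\in\Xi$ is ramified at some prime outside $\Sigma$, and so
$F_\infty\cap K(V)=K$. Set
$$
\Gamma=\Gal(F_\infty/K),\qquad \Lambda=\Z_2[[\Gamma]].
$$
The ring $\Lambda$ is compact and local, and we denote its maximal ideal by
$\fm$. All $\Lambda$-modules and homomorphisms are understood to be continuous.
We regard $\lambda\in\Lambda$ as a measure on $\Gamma$, write $\lambda[U]$ for the
measure of an open and closed subset $U$, and put
$$
\lambda(\chi)=\int_\Gamma(-1)^{\chi}\,d\lambda,\qquad
U_\chi=\{g\in\Gamma\mid \chi(g)=1\}.
$$
Thus $\lambda(0)$ is the augmentation of $\lambda$.

If $M$ is a finite $\Lambda$-module, then $G_K$ acts diagonally on
$T\otimes M$. Define $\Sel(M)\subset H^1(K,T\otimes M)$ by the following local
conditions $H^1_f(K_v,T\otimes M)$:

$\bullet$ for $v\in\Sigma$, where $G_v$ acts trivially on $M$, the image of
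$A(K_v)\otimes M$ under the Kummer map;

$\bullet$ for silent $v$, the whole of $H^1(K_v,T\otimes M)$;

$\bullet$ for all other $v$, the unramified classes.

At a silent prime we have $H^0(K_v,V)=0$. Local duality and the Euler
characteristic formula then show that $H^i(K_v,T\otimes M)=0$ for all $i$.

\begin{Lem}\label{exact}
For every $v$, the functor $M\mapsto H^1_f(K_v,T\otimes M)$ preserves
surjections, and if $M'\subset M$ then $H^1_f(K_v,T\otimes M')$ is the inverse
image of $H^1_f(K_v,T\otimes M)$. The functor $\Sel$ is left exact.
\end{Lem}

\begin{proof}
The local assertions are clear at silent primes. At the other primes outside
$\Sigma$ they hold because inertia acts trivially. For $v\in\Sigma$, the first
follows from the definition. The second follows from the fact that a class lies
in $H^1_f(K_v,T\otimes M)$ if and only if every homomorphism $M\to\Q_2/\Z_2$
carries it into the kernel of $H^1(K_v,W)\to H^1(K_v,A)$. To check this fact one
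may assume that $M$ is cyclic, and it is then the Kummer sequence. Left exactness
follows because $H^0(K,T\otimes M)=0$ for all $M$.
\end{proof}

With $F$ running over the finite extensions of $K$ in $F_\infty$, put
$$
\cS=\varinjlim\Sel_{2^\infty}(A/F),\qquad X=\cS^\vee,
$$
where $\vee$ denotes the Pontryagin dual.

\begin{Prop}\label{control}
There is a functorial isomorphism $\Sel(M)\simeq\Hom_\Lambda(X,M)$.
\end{Prop}

\begin{proof}
The module $\Lambda^\vee$ is the union of the modules $I_{F,m}$ of functions
$\Gal(F/K)\to2^{-m}\Z/\Z$. Shapiro's lemma identifies $\Sel(I_{F,m})$ with
$\Sel_{2^m}(A/F)$, and the direct limit of these groups is $\cS$. As
$M^\vee=\Hom_\Lambda(M,\Lambda^\vee)$, we obtain a natural map
$$
\Sel(M)\to\Hom_\Lambda(M^\vee,\cS)=\Hom_\Lambda(X,M).
$$
Choose $k$ generators of $M^\vee$. They identify $M$ with the common kernel of
the maps $(\Lambda^\vee)^k\to\Lambda^\vee$ given by the relations among them.
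Inside any finite submodule of $(\Lambda^\vee)^k$ containing $M$, finitely many of
these maps cut out $M$. By left exactness, $\Sel(M)$ is therefore the common
kernel of the corresponding maps $\cS^k\to\cS$, and this is
$\Hom_\Lambda(M^\vee,\cS)$.
\end{proof}

For $\chi\in\Xi$, let $A^\chi$ be the corresponding twist, and let
$X_\chi=X\otimes_\Lambda\Z_2$, where $\Lambda$ acts on $\Z_2$ by
$\lambda\mapsto\lambda(\chi)$. Put $d=\dim_{\F_2}\Sel_2(A/K)$.

\begin{Cor}\label{parity}
The $\Lambda$-module $X$ is generated by $d$ elements. Restriction identifies
$\Sel_{2^\infty}(A^\chi/K)$ with the subgroup $X_\chi^\vee$ of $\cS$, and the
$\Z_2$-rank of $X_\chi$ is odd for every $\chi\in\Xi$.
\end{Cor}

\begin{proof}
Apply Proposition \ref{control} to $M=\Z/2^m\Z$, with $\Gamma$ acting by
$(-1)^\chi$. Then $\Sel(M)=\Sel_{2^m}(A^\chi/K)$. Together with Nakayama's lemma,
this gives the first two claims, and shows that $\Sel_2(A^\chi/K)$ has dimension
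$d$ for every $\chi$. Now $A^\chi$ is the Jacobian of a curve with a rational
point, so its Cassels--Tate pairing is alternating (see \cite{PS}). As
$A^\chi(K)[2]=0$, it follows that $\rk X_\chi\equiv d\pmod 2$. By hypothesis
this rank is odd when $\chi=0$.
\end{proof}


\section{Relations}\label{S:relations}


We shall index the relations of $X$ by a basis of $\Sel_2(A/K)$. For this we
recall the Cassels--Tate pairing for finite Galois modules, in the form given by
Morgan and Smith \cite{MS}, following Flach \cite{Fl}. Let
$$
\cE:\quad 0\to M'\to M\to M''\to0
$$
be an exact sequence of finite $\Lambda$-modules. Write $\Sel^*(M')$ for the
Selmer group of the Cartier dual of $T\otimes M'$, formed with the orthogonal
complements of our local conditions. Let $x$ and $y$ be cocycles representing
classes in $\Sel(M'')$ and $\Sel^*(M')$. Choose

$\bullet$ a cochain $\tilde x\in C^1(G_K,T\otimes M)$ lifting $x$;

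$\bullet$ a cochain $\eta\in C^2(G_K,\overline K^\times)$ with
$\partial\eta=\partial\tilde x\cup y$;

$\bullet$ for each $v$, a cocycle $x_v$ lifting $x|_{G_v}$ whose class lies in
$H^1_f(K_v,T\otimes M)$,

\noindent and set
\begin{equation}\label{pairing}
(x,y)_\cE=\sum_v\inv_v\big((\tilde x-x_v)\cup y-\eta\big)\in\Q/\Z.
\end{equation}
Lemma \ref{exact} says that $T\otimes\cE$ is an exact sequence of modules with
local conditions in the sense of \cite{MS}. The following is therefore a special
case of the main theorem of that paper.

\begin{Thm}[Morgan--Smith]\label{MS}
The formula \eqref{pairing} defines a bilinear pairing
$\Sel(M'')\times\Sel^*(M')\to\Q/\Z$, independent of all choices, whose left kernel
is the image of $\Sel(M)$. If $(\alpha',\alpha,\alpha''):\cE_1\to\cE_2$ is a
morphism of exact sequences, and $\alpha'^*$ is the dual of $\alpha'$, then
$$
(\alpha''x,y)_{\cE_2}=(x,\alpha'^*y)_{\cE_1}.
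$$
\end{Thm}

In what follows $M'$ is always killed by $2$, and we view the pairing as taking
values in $\F_2$. The Weil pairing identifies $\Sel^*(\F_2)$ with
$\Sel(\F_2)=\Sel_2(A/K)$.

Fix a presentation
$$
0\to N\to\Lambda^d\to X\to0.
$$
Since $\Hom_\Lambda(X,\F_2)$ has dimension $d$, we have $N\subset\fm\Lambda^d$,
and the coordinate maps $\Lambda^d\to\F_2$ give a basis $x_1,\dots,x_d$ of
$\Sel(\F_2)$.

\begin{Prop}\label{matrix}
There are generators $r_1,\dots,r_d$ of $N$ with the following property. Suppose
that $\cE$ is an exact sequence with $M'=\F_2$, that $h:\Lambda^d\to M$ is a
homomorphism with $h(N)\subset M'$, and that $x\in\Sel(M'')$ corresponds to the
induced map $X\to M''$. Then
\begin{equation}\label{relation}
h(r_b)=(x,x_b)_\cE\qquad(1\le b\le d).
\end{equation}
\end{Prop}

\begin{proof}
For an open submodule $P\subset\Lambda^d$ containing $\fm N$, put
$N_P=N/(N\cap P)$. This is a finite $\F_2$-vector space on which $\Gamma$ acts
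trivially, and there is an exact sequence
$$
\cE_P:\quad0\to N_P\to\Lambda^d/P\to\Lambda^d/(N+P)\to0.
$$
Let $\xi_P$ be the Selmer class of the quotient map $X\to\Lambda^d/(N+P)$. As
$\Sel^*(N_P)=\Sel(\F_2)\otimes N_P^\vee$, there is a unique $r_{b,P}\in N_P$ such
that
$$
\varphi(r_{b,P})=(\xi_P,x_b\otimes\varphi)_{\cE_P}
\qquad\text{for all }\varphi\in N_P^\vee.
$$
By Theorem \ref{MS} these elements are compatible as $P$ shrinks. Since $N$ is
compact, they are the images of a single $r_b\in N$. Given $h$ as in the
statement, we take $P=\ker h$ and apply Theorem \ref{MS} to the morphism
$\cE_P\to\cE$ induced by $h$. This proves \eqref{relation}.

If the $r_b$ did not generate $N$, they would all be killed by some nonzero
homomorphism $\varphi:N\to\F_2$. Choose an open submodule $P$ with
$N\cap P=\ker\varphi$, and let $h:\Lambda^d\to\Lambda^d/P$ be the quotient map. By
\eqref{relation} the class $\xi_P$ lies in the left kernel of the pairing, and so
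it lifts to a homomorphism $X\to\Lambda^d/P$. Let $h'$ be the composite of this
with $\Lambda^d\to X$. Then $h-h'$ takes values in $N_P=\F_2$, so it kills
$\fm\Lambda^d$. But its restriction to $N$ is $\varphi$, a contradiction.
\end{proof}

Let $\Phi\in M_d(\fm)$ be the matrix with columns $r_1,\dots,r_d$, so that
\begin{equation}\label{presentation}
X=\Lambda^d/\Phi\Lambda^d,\qquad X_\chi=\Z_2^d/\Phi(\chi)\Z_2^d.
\end{equation}
For $\chi,\psi\in\Xi$ we define
$$
B(\chi,\psi)=\Phi[U_\chi\cap U_\psi]\bmod 2\ \in M_d(\F_2).
$$


\section{Auxiliary characters}\label{S:characters}


Fix indices $1\le a_0<b_0\le d$, and let $J\in M_d(\F_2)$ be the matrix whose only
nonzero entries are in positions $(a_0,b_0)$ and $(b_0,a_0)$.

\begin{Prop}\label{chebotarev}
There is an infinite sequence $\chi_1,\chi_2,\dots$ in $\Xi$ such that
$B(\chi_i,\chi_i)=0$ for all $i$, and $B(\chi_i,\chi_j)=J$ whenever $i\ne j$.
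\end{Prop}

The proof occupies the rest of this section. Suppose that
$\chi_1,\dots,\chi_k$ ($k\ge0$) are linearly independent and satisfy
$B(\chi_i,\chi_i)=0$. It is enough to find $\psi\in\Xi$, outside their span, with
\begin{equation}\label{goal}
B(\psi,\psi)=0,\qquad B(\chi_i,\psi)=J\quad(1\le i\le k).
\end{equation}

Let $F$ be the field cut out by $\chi_1,\dots,\chi_k$, and put $L=F(V)$, so that
$\Gal(L/K)=S_n\times\Gal(F/K)$. The ring
$$
R=\F_2[\ep_1,\dots,\ep_k]/(\ep_1,\dots,\ep_k)^2
$$
is a quotient of $\Lambda$ by way of $g\mapsto1+\sum\chi_i(g)\ep_i$. The image of
$\lambda$ is $\lambda(0)+\sum\lambda[U_{\chi_i}]\ep_i$, and so the image of $\Phi$
is zero. We thus have a surjection $X\to R^d$. Let $z=(z_1,\dots,z_d)$ be a cocycle
representing the corresponding class in $\Sel(R^d)$.

Let $G_K'$ be the closed commutator subgroup of $G_K$. As $n$ is odd, $G_K'$
contains an element $g_0$ which acts on $V$ as an $n$-cycle. Replacing $g_0$ by
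its prime-to-$2$ part, we may assume that it has odd order in every finite
quotient of $G_K$. After changing $z$ by a coboundary, we may then assume that
$z(g_0)=0$.

\begin{Lem}\label{onto}
The homomorphism $z|_{G_L}:G_L\to V\otimes R^d$ is surjective.
\end{Lem}

\begin{proof}
The image is stable under $S_n\times\Gal(F/K)$. Since $V$ is absolutely
irreducible, it has the form $V\otimes M$ for a $\Lambda$-submodule
$M\subset R^d$. The class of $z$ with coefficients in $V\otimes(R^d/M)$ is inflated
from $\Gal(L/K)$, and so it vanishes by \eqref{vanishing}. This class corresponds
to the surjection $X\to R^d/M$, whence $M=R^d$.
\end{proof}

Extend the Weil pairing to an $R$-bilinear pairing
$$
\langle\ ,\ \rangle:(V\otimes R)\times(V\otimes R)\to R.
$$
Because $\Gamma$ has exponent $2$, this is equivariant for the \emph{trivial} action
of $G_K$ on the target. Our local conditions are isotropic for the resulting cup
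product. The class of $z_a\cup z_b$ in $\mathrm{Br}(K)[2]\otimes R$ is therefore
locally trivial, and so is zero. Choose continuous functions
$\gamma_{ab}:G_K\to R$ such that
\begin{equation}\label{gamma}
\gamma_{ab}(gh)=\gamma_{ab}(g)+\gamma_{ab}(h)+\langle z_a(g),gz_b(h)\rangle.
\end{equation}

\begin{Lem}\label{element}
There is an element $g_1\in G_K'$ which acts on $V$ as an $n$-cycle and satisfies
$$
z(g_1)=0,\qquad\gamma_{ab}(g_1)=J_{ab}(\ep_1+\dots+\ep_k)\quad\text{for all }a,b.
$$
\end{Lem}

\begin{proof}
On the closed subgroup generated by $g_0$, the cocycle $z$ vanishes and
$\gamma_{ab}$ is a homomorphism. Hence $\gamma_{ab}(g_0)=0$. For $g,h\in G_L$ we have
$z([g,h])=0$, and \eqref{gamma} gives
$$
\gamma_{ab}([g,h])=\gamma_{ab}(gh)+\gamma_{ab}(hg)
=\langle z_a(g),z_b(h)\rangle+\langle z_a(h),z_b(g)\rangle.
$$
Take $v,v'\in V$ with $\langle v,v'\rangle=1$. By Lemma \ref{onto} we may arrange
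that $z_{a_0}(g)=v$, that $z_{b_0}(h)=v'\otimes\sum\ep_i$, and that all other
coordinates of $z(g)$ and $z(h)$ vanish. Then $g_1=[g,h]g_0$ has the required
properties.
\end{proof}

Let $L'\supset L$ be a finite Galois extension of $K$ such that $z$ and all of the
$\gamma_{ab}$ factor through $\Gal(L'/K)$. Let $\Sigma'$ be the union of $\Sigma$ and
the set of primes ramified in $L'$, and let $L''$ be the compositum of $L'$ with the
ray class field of $K$ of modulus $4\prod_{v\in\Sigma'}v$. By the Chebotarev theorem
there is a prime $\fq\notin\Sigma'$, and a choice of decomposition group $G_\fq$,
whose Frobenius agrees with $g_1$ on $L''$. The prime $\fq$ is silent. Since
$g_1\in G_K'$, it has a generator $\pi$ which is a square in $K_v$ for all
$v\in\Sigma'$. Let $\psi$ be the character of $K(\sqrt\pi)$. It is ramified exactly
at $\fq$, it belongs to $\Xi$, and it is not in the span of the $\chi_i$.

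Let $R'$ be one of the quotients $\F_2$ or $\F_2[\ep_i]/(\ep_i^2)$ of $R$. Let
$t:R\to R'\to\F_2$ be the constant coefficient in the first case, and the coefficient
of $\ep_i$ in the second. Adjoin a variable $\delta$ with $\delta^2=0$, and let
$g\in\Gamma$ act on $R'[\delta]$ through the product of $1+\psi(g)\delta$ with its
image in $R'$. We obtain an exact sequence of $\Lambda$-modules
$$
\cE:\quad0\to R'\delta\to R'[\delta]\to R'\to0.
$$
The pairing $t\langle\ ,\ \rangle$ identifies $V\otimes R'$ with the Cartier dual of
$V\otimes R'\delta$, and carries $\Sel(R')$ into $\Sel^*(R'\delta)$. We keep the
notation $z_a$ for the image of $z_a$ with coefficients in $V\otimes R'$.

\begin{Lem}\label{value}
We have $(z_a,z_b)_\cE=t(\gamma_{ab}(g_1))$.
\end{Lem}

\begin{proof}
In \eqref{pairing}, let $\tilde x$ be $z_a$ itself, viewed in $V\otimes R'[\delta]$.
Then $\partial\tilde x=(\psi\cup z_a)\delta$, and so we may take
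$\eta=\psi\cup t(\gamma_{ab})$, with values in $\F_2=\mu_2$.

If $v\in\Sigma'$, then $\psi$ vanishes on $G_v$. We may take $x_v=\tilde x|_{G_v}$,
and the term at $v$ is zero. If $v\notin\Sigma'\cup\{\fq\}$, then all of the modules
and cochains in sight are inflated from the unramified quotient $\widehat\Z$ of $G_v$.
As $H^2(\widehat\Z,-)$ vanishes on finite modules, we may choose $x_v$ to be inflated
as well, and the term at $v$ is again zero. Finally, $z$ vanishes on $G_\fq$, so we
may take $x_\fq=0$. On this group $t(\gamma_{ab})$ is the unramified character which
takes the value $t(\gamma_{ab}(g_1))$ on Frobenius. Since $\psi$ is ramified at $\fq$,
this value is equal to $\inv_\fq(\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chebotarev}]
We verify \eqref{goal}. Let $h:\Lambda^d\to R'[\delta]$ be the $a$-th coordinate map.
If $R'=\F_2$, then $h(r_b)=B(\psi,\psi)_{ab}\,\delta$. By \eqref{relation} and Lemmas
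\ref{element} and \ref{value}, this is zero.

Now take $R'=\F_2[\ep_i]/(\ep_i^2)$. The image of $\lambda\in\Lambda$ in $R'[\delta]$ is
$$
\lambda(0)+\lambda[U_{\chi_i}]\ep_i+\lambda[U_\psi]\delta
+\lambda[U_{\chi_i}\cap U_\psi]\ep_i\delta,
$$
and so $h(r_b)=B(\chi_i,\psi)_{ab}\,\ep_i\delta$. We may therefore apply
\eqref{relation} to
$$
\cE':\quad0\to\F_2\ep_i\delta\to R'[\delta]\to R'[\delta]/(\ep_i\delta)\to0
$$
and to the class $x$ induced by $h$. The identity map of $R'[\delta]$ defines a morphism
$\cE'\to\cE$ which sends $x$ to $z_a$, and whose dual sends $z_b$ to $x_b$. Hence
$$
B(\chi_i,\psi)_{ab}=(x,x_b)_{\cE'}=(z_a,z_b)_\cE=J_{ab}.
$$
This completes the proof.
\end{proof}


\section{Interpolation}\label{S:interpolation}


Let $\alpha$ run over the pairs $(a,b)$ with $1\le a<b\le d$, and let
$\cO=\Z_2\langle s_\alpha\rangle$ be the ring of power series over $\Z_2$, in variables
$s_\alpha$, whose coefficients tend to zero. It is a $2$-adically complete Noetherian
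domain with $\cO/2\cO=\F_2[s_\alpha]$. Let $Z\in M_d(\cO)$ be the alternating matrix
whose entries above the diagonal are the $s_\alpha$.

\begin{Prop}\label{rho}
There is a ring homomorphism $\rho:\Lambda\to\cO$ with the following properties.

(i) The constant term of $\rho(\lambda)$ is $\lambda(0)$, and
$\rho(\lambda)\equiv\lambda(0)\pmod{4\cO}$.

(ii) If $\lambda(\chi)=0$ for all $\chi\in\Xi$, then $\rho(\lambda)=0$.

(iii) We have $\rho(\Phi)\equiv\Phi(0)+4Z\pmod{8\cO}$.
\end{Prop}

\begin{proof}
For each $\alpha$, let $\chi_{\alpha,1},\chi_{\alpha,2},\dots$ be the sequence given by
Proposition \ref{chebotarev} with $(a_0,b_0)=\alpha$. Fix a nonprincipal ultrafilter on
the positive integers. If a $\Z_2$-valued expression depends on finitely many indices
$i(\alpha,\nu)$, we write $\mathrm{Lim}$ for its iterated limit as each index tends to
infinity along the ultrafilter. The limits are nested in the lexicographic order of the
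pairs $(\alpha,\nu)$, and they exist because $\Z_2$ is compact.

Let $\lambda\in\Lambda$. For tuples $j=(j_\alpha)$ and $l=(l_\alpha)$ of nonnegative
integers, put
$$
\lambda\{j\}=\mathrm{Lim}\ \lambda\Big(\sum_\alpha\sum_{\nu=1}^{j_\alpha}
\chi_{\alpha,i(\alpha,\nu)}\Big),\qquad
y_l=\mathrm{Lim}\ \lambda\Big[\bigcap_\alpha\bigcap_{\nu=1}^{l_\alpha}
U_{\chi_{\alpha,i(\alpha,\nu)}}\Big].
$$
In particular $y_0=\lambda(0)$. For each $j$, the map $\lambda\mapsto\lambda\{j\}$ is a
ring homomorphism. Write each factor $(-1)^\chi$ in the integral defining
$\lambda\{j\}$ as $1-2\cdot\mathbf 1_{U_\chi}$, and expand the product. The limit of each
resulting term depends only on the number of indices that it involves for each $\alpha$.
Thus
$$
\lambda\{j\}=\sum_l y_l\prod_\alpha\binom{j_\alpha}{l_\alpha}(-2)^{l_\alpha}
=\ell\Big(\prod_\alpha(1-2Y_\alpha)^{j_\alpha}\Big),
$$
where $\ell:\Z[Y_\alpha]\to\Z_2$ is the linear map sending the monomial $Y^l$ to $y_l$.
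Now define
$$
\rho(\lambda)=\sum_m\ell\Big(\prod_\alpha(Y_\alpha^2-Y_\alpha)^{m_\alpha}\Big)
\prod_\alpha4^{m_\alpha}\binom{s_\alpha}{m_\alpha}.
$$
For an integer $e\ge1$, the $2$-adic valuation of $4^e/e!$ is at least $e+1$. The series
therefore converges in $\cO$, and
\begin{equation}\label{linear}
\rho(\lambda)\equiv\lambda(0)+4\sum_\alpha\ell(Y_\alpha^2-Y_\alpha)s_\alpha\pmod{8\cO}.
\end{equation}
Since $(1-2Y)^2=1+4(Y^2-Y)$, the value of $\rho(\lambda)$ at a tuple $j$ of nonnegative
integers is $\lambda\{2j\}$. An element of $\cO$ is determined by its values at such
tuples. It follows that $\rho$ is a ring homomorphism satisfying (i) and (ii).

Apply \eqref{linear} to the entries of $\Phi$. Modulo $2$, the matrices
$\ell(Y_\alpha)$ and $\ell(Y_\alpha^2)$ are limits of $B(\chi_{\alpha,i},\chi_{\alpha,i})$
and of $B(\chi_{\alpha,i},\chi_{\alpha,i'})$ with $i\ne i'$, respectively. Part (iii) now
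follows from Proposition \ref{chebotarev}.
\end{proof}

We next study matrices of the shape occurring in (iii). A bar denotes reduction modulo
$2$, and the rank of a matrix over a domain is its rank over the field of fractions. Call
an alternating matrix over $\cO/2\cO$ \emph{generic} if its entries above the diagonal are
polynomials of degree one whose linear parts are linearly independent.

If $H$ is an alternating matrix of odd size $e$ in characteristic $2$, write $p(H)$ for the
column vector of its principal Pfaffians of size $e-1$, with $p(H)=1$ if $e=1$. Then
$p(H)^tH=0$, and the adjugate of $H$ is $p(H)p(H)^t$. If $e\ge3$, every nonzero vector over
$\overline\F_2$ spans the kernel of some alternating matrix, and so, after scaling that
matrix, is a value of $p$. Hence, for any odd $e$ and generic $H$, no nonzero homogeneous
polynomial over $\F_2$ vanishes at $p(H)$.

\begin{Lem}\label{torsionfree}
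Suppose that $e$ is odd, that $\Psi\in M_e(\cO)$ has determinant zero, and that
$\overline\Psi$ is a generic alternating matrix. Then $\cO^e/\Psi\cO^e$ is torsion-free of
rank one.
\end{Lem}

\begin{proof}
We may assume that $e\ge3$. Put $Q=\cO^e/\Psi\cO^e$, and consider first the
$\cO/2\cO$-module $Q/2Q$. The kernel of $\overline\Psi$ is reflexive of rank one over a
polynomial ring, and so is free. Hence $Q/2Q$ has projective dimension at most two, and its
associated primes have height at most two. On the other hand, $Q/2Q$ is locally free of
rank one away from the locus where $\overline\Psi$ has rank at most $e-3$, and this locus
has codimension three. Thus $Q/2Q$ is torsion-free of rank one.

As $\det\Psi=0$, the module $Q'=Q/Q_\tors$ has rank at least one, and the same is then true
of $Q'/2Q'$ over $\cO/2\cO$. The surjection $Q/2Q\to Q'/2Q'$ is therefore an isomorphism,
and $Q'$ has rank one. Since $Q'$ has no $2$-torsion, the kernel of this surjection is
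$Q_\tors/2Q_\tors$. Nakayama's lemma gives $Q_\tors=0$.
\end{proof}

\begin{Prop}\label{algebra}
Let $\Theta_0\in2M_d(\Z_2)$ and $u_0\in\Z_2^d$. Suppose that $\Theta\in M_d(\cO)$ and
$u\in\cO^d$ satisfy
$$
\Theta\equiv\Theta_0+4Z\pmod{8\cO},\qquad u\equiv u_0\pmod{4\cO},
$$
and that the augmented matrix $(\Theta\mid u)$ has rank less than $d$. Then
$u\in\Theta\cO^d$.
\end{Prop}

\begin{proof}
Let $N_1$ and $N_2$ be the left and right kernels of $\Theta_0/2$ modulo $2$, and let $e$
be their common dimension. Choose $g,h\in\mathrm{GL}_d(\Z_2)$ such that the last $e$ columns
of $\overline g$ and $\overline h$ are bases of $N_1$ and $N_2$, and
$$
g^t\Theta h=\begin{pmatrix}2\Theta_{11}&4\Theta_{12}\\4\Theta_{21}&4\Theta_{22}\end{pmatrix},
\qquad\overline\Theta_{11}=1,
$$
where the blocks have entries in $\cO$ and $\Theta_{22}$ has size $e$. If $N_1=N_2$, we use
the same basis for both. Let $Z_{21}$ and $Z_{22}$ be the corresponding blocks of
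$\overline{g^tZh}$. Then $\overline\Theta_{21}$ and $\overline\Theta_{22}$ differ from
$Z_{21}$ and $Z_{22}$ by constant matrices. Write $g^tu=(u',u'')$ and $g^tu_0=(u_0',u_0'')$,
and put
$$
\Psi=\Theta_{22}-2\Theta_{21}\Theta_{11}^{-1}\Theta_{12},\qquad
w=u''-2\Theta_{21}\Theta_{11}^{-1}u'.
$$
Row reduction shows that $(\Psi\mid w)$ has rank less than $e$. In particular $e\ge1$ and
$\det\Psi=0$.

We claim that $e$ is odd and that $\overline\Psi$ is a generic alternating matrix. Write
$\overline\Psi=C+Z_{22}$ with $C$ constant. The homogeneous part of degree $e$ of
$\det\overline\Psi$ is $\det Z_{22}$. As this vanishes, no alternating form on $\F_2^d$
pairs $N_1$ perfectly with $N_2$. If $N_1\cap N_2$ had even dimension, we could construct
such a form by taking a symplectic form on the intersection and pairing its complements in
$N_1$ and $N_2$ with each other. If it had odd dimension and $N_1\ne N_2$, we could do the
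same after setting aside one basis vector of the intersection and one of each complement,
pairing the first of these nontrivially with each of the other two. Hence $N_1=N_2$ and $e$
is odd. It follows that $Z_{22}$ is alternating, and that its entries above the diagonal,
together with all entries of $Z_{21}$, are independent linear forms. The part of degree
$e-1$ of $\det\overline\Psi$ is $p(Z_{22})^tC\,p(Z_{22})$. Its vanishing shows that $C$ is
alternating, and the claim follows.

By Lemma \ref{torsionfree}, $\Psi$ has rank $e-1$, and $\Psi\cO^e$ contains every vector of
the form $w/2^i$ which lies in $\cO^e$. The reduction of such a vector is therefore
orthogonal to $p=p(\overline\Psi)$. For $i=0$ this says that $p^t\,\overline{u_0''}=0$. The
entries of $p$ are linearly independent over $\F_2$, and so $u_0''$ and $w$ are divisible by
$2$. For $i=1$ we now find
$$
p^t\big(\overline{u_0''/2}+\overline\Theta_{21}\overline{u_0'}\big)=0.
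$$
The entries of $Z_{21}$ are variables which do not occur in $p$. Comparing their
coefficients gives $\overline{u_0'}=0$, and then $\overline{u_0''/2}=0$. Thus $u'$ is
divisible by $2$ and $w$ is divisible by $4$. Write $w/4=\Psi v''$ with $v''\in\cO^e$, and put
$$
v'=\Theta_{11}^{-1}(u'/2-2\Theta_{12}v'')\in\cO^{d-e}.
$$
Then $g^t\Theta h$ carries $(v',v'')$ to $g^tu$, as required.
\end{proof}


\section{Capitulation}\label{S:capitulation}


For $\chi\in\Xi$, let $\cD_\chi\subset\cS$ be the maximal divisible subgroup of
$\Sel_{2^\infty}(A^\chi/K)$.

\begin{Thm}\label{final}
Let $\cL\in\Lambda$ satisfy $\cL(0)\ne0$, and let $\Xi(\cL)$ be the set of $\chi\in\Xi$ for
which $\cL(\chi)\ne0$ and $\Sel_{2^\infty}(A^\chi/K)$ has corank one. Then
$$
\Sel_{2^\infty}(A/K)\subset\sum_{\chi\in\Xi(\cL)}\cD_\chi.
$$
\end{Thm}

\begin{proof}
An element of $X$ annihilates $\cD_\chi$ if and only if its image in $X_\chi$ is torsion.
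Suppose that $u\in\Lambda^d$ has torsion image in $X_\chi$ for every $\chi\in\Xi(\cL)$. By
Pontryagin duality, it suffices to show that the image of $u$ in $X_0$ is zero.

Let $\Delta\in\Lambda$ be a $d\times d$ minor of $(\Phi\mid u)$, and let $\chi\in\Xi$ satisfy
$\cL(\chi)\ne0$. By Corollary \ref{parity} the rank of $X_\chi$ is odd. If it is at least
three, then $\Phi(\chi)$ has rank at most $d-3$, by \eqref{presentation}. If it is one, then
$\Phi(\chi)$ has rank $d-1$ and $u(\chi)\in\Phi(\chi)\Q_2^d$. In either case
$\Delta(\chi)=0$. Proposition \ref{rho} now gives $\rho(\cL)\rho(\Delta)=0$ and
$\rho(\cL)\ne0$, so that $\rho(\Delta)=0$.

Thus $(\rho(\Phi)\mid\rho(u))$ has rank less than $d$. By Propositions \ref{rho} and
\ref{algebra} we have $\rho(u)\in\rho(\Phi)\cO^d$. Taking constant terms, we conclude that
$u(0)\in\Phi(0)\Z_2^d$.
\end{proof}

Since $A(F_\infty)[2]=0$, the restriction maps $\Sel_{2^\infty}(A/F)\to\cS$ are injective.
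Theorem \ref{B} is therefore the case $\cL=1$ of Theorem \ref{final}, with the given places
included in $\Sigma$.

Now take $K=\Q$, and let $A=E$ be as in Theorem \ref{A}. By Monsky's theorem \cite{Mon}, the
corank of $\Sel_{2^\infty}(E/\Q)$ is odd if and only if $w(E)=-1$, so Theorem \ref{final}
applies. If $\chi\in\Xi(\cL)$ and $E^\chi(\Q)$ is infinite, then
$$
\cD_\chi=E^\chi(\Q)\otimes\Q_2/\Z_2\subset E(F_\infty)\otimes\Q_2/\Z_2.
$$
Consequently $\Sha(E/\Q)[2^\infty]$ dies in $H^1(F_\infty,E)$ as soon as there is an
$\cL\in\Lambda$ such that
\begin{equation}\label{points}
\cL(0)\ne0,\quad\text{and}\quad E^\chi(\Q)\text{ is infinite for every }\chi\in\Xi(\cL).
\end{equation}

\begin{Prop}\label{heegner}
If $L'(E,1)\ne0$, then there is an $\cL\in\Lambda$ satisfying \eqref{points}.
\end{Prop}

\begin{proof}
We use standard properties of Heegner points, for which see \cite[Chapter 3]{Da}. By a
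theorem of Waldspurger \cite{Wa}, there is an imaginary quadratic field $k$ of discriminant
less than $-4$, split at the bad primes of $E$, such that the twist of $E$ by $k$ has nonzero
central $L$-value. Let $k[m]$ be the ring class field of conductor $m$, and let
$y_m\in E(k[m])$ be the Heegner point of that conductor. The Gross--Zagier formula \cite{GZ}
shows that $\Tr_{k[1]/k}\,y_1$ has infinite order. As $w(E)=-1$, this point is fixed by
complex conjugation modulo torsion. Hence $P=\Tr_{k[1]/\Q}\,y_1$ has infinite order.

Let $F\subset F_\infty$ be a number field, and let $m$ be the product of the primes ramified
in $F$. These primes are odd, so genus theory gives $F\subset k[m]$. The norm relations for
Heegner points give
$$
\Tr_{k[m]/\Q}\,y_m=\prod_{q\mid m}(a_q-\nu_q)\cdot P,
$$
where $a_q$ is the trace of Frobenius on $T$ and $\nu_q$ is the number of ideals of $k$ of
norm $q$. The field $k$ does not depend on $\Sigma$, and we may and do assume that $\Sigma$
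was chosen to contain the primes ramified in $k$. Then each $\nu_q$ is even, while each $a_q$
is odd because $q$ is silent. So $P$ is a trace from $E(F)\otimes\Z_2$ for every $F$. By
compactness there is a trace-compatible family $P_F\in E(F)\otimes\Z_2$ with $P_\Q=P$.

Fix an embedding $F_\infty\subset\Q_2$, and a continuous homomorphism
$\log:E(\Q_2)\to\Z_2$ with finite kernel. The elements
$$
\sum_{\sigma\in\Gal(F/\Q)}\log(\sigma P_F)\,\sigma\in\Z_2[\Gal(F/\Q)]
$$
define $\cL\in\Lambda$, and $\cL(0)=\log P\ne0$. If $\chi$ factors through $\Gal(F/\Q)$ and
$\cL(\chi)\ne0$, then $\sum(-1)^{\chi(\sigma)}\sigma P_F$ has infinite order, and so
$E^\chi(\Q)$ is infinite.
\end{proof}

When $L'(E,1)=0$ we appeal instead to the following result, which shows that $\cL=1$
satisfies \eqref{points}.

\begin{Thm}[\cite{OA}]\label{converse}
Let $E'$ be any elliptic curve over $\Q$. If $\Sel_{2^\infty}(E'/\Q)$ has corank one, then
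$E'(\Q)$ has rank one.
\end{Thm}

In either case, each class in $\Sha(E/\Q)[2^\infty]$ dies over a number field contained in
$F_\infty$. Such a field is multiquadratic, and all places of $\Sigma$ split completely in
it. This proves Theorem \ref{A}.

It remains to explain why twists of odd sign cannot give the same conclusion when $w(E)=+1$.

\begin{Prop}\label{even}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]=0$ and $w(E)=+1$, and let $\omega$ be the
number of odd primes of bad reduction. Suppose that a class of order $2^m$ in $H^1(\Q,E)$
dies over a multiquadratic field $F$. Then there are at least $2^{m-2\omega-4}-1$ nontrivial
characters $\chi$ of $\Gal(F/\Q)$ for which $w(E^\chi)=+1$ and $E^\chi(\Q)$ is infinite.
\end{Prop}

\begin{proof}
Let $r$ be the number of such characters, and put $G=\Gal(F/\Q)$ and $M=E(F)\otimes\Z_2$.
As $G$ is a $2$-group and $E(\Q)[2]=0$, the module $M$ is torsion-free. Hence
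$H^1(G,M^G)=0$, and the given class yields an element of order $2^m$ in $H^1(G,M/M^G)$.

The decomposition groups at $2$, at $\infty$, and at the bad primes are together generated
by at most $2\omega+4$ elements of $G$. A character which is trivial on all of these has
$w(E^\chi)=w(E)=+1$. Next, a nontrivial character is nontrivial on exactly half of $G$, and
is trivial on the identity. So, given a nonempty set of nontrivial characters, there is an
element of $G$ on which more than half of them are nontrivial. Applying this repeatedly to our
$r$ characters, we obtain in all
$$
t\le2\omega+4+\log_2(r+1)
$$
elements $\sigma_1,\dots,\sigma_t$ such that every character occurring in
$(M/M^G)\otimes\Q_2$ is nontrivial on one of them. Then $\prod(1+\sigma_i)$ kills the
torsion-free module $M/M^G$, and it acts on $H^1(G,M/M^G)$ as multiplication by $2^t$.
Therefore $m\le t$.
\end{proof}


\end{document}
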